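\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\DD}{\mathbb D}\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}\newcommand{\sT}{\mathsf T}\newcommand{\sF}{\mathsf F}
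\newcommand{\sh}{\mathsf h}\newcommand{\one}{\mathbf 1}\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}\newcommand{\rhobar}{\overline\rho}
\newcommand{\LL}{\overline L^{\otimes}}
\newcommand{\tind}{\operatorname{ind}_K^{\otimes\Qp}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Gal}{Gal}

\title{Breuil's functor for $\GL_n(K)$ on the mod $p$ cohomology of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be any finite extension of $\Qp$ and $2\le n<p$. We apply Breuil's generalization of Colmez's functor to the multiplicity space of a Galois representation in the mod $p$ cohomology of a Harris--Taylor Shimura variety. We assume that the local Galois representation $\rhobar$ is generic, and indecomposable if $n\ge3$. The result is a direct sum of copies of the tensor induction of $\Delta(\theta)\circ\rhobar$, where $\Delta(\theta)$ is the Weyl module of highest weight $(n-1,\dots,1,0)$. For $n=2$ this is, up to the multiplicity, the formula conjectured by Breuil, Herzig, Hu, Morra and Schraen. For every $n\ge 3$ it corrects that formula.
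\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preamble}

Let $p$ be a prime, $K$ an extension of $\Qp$ of finite degree $d$, and $\F$ a large finite field of characteristic $p$. For $\GL_2(\Qp)$, Colmez's functor recovers a local Galois representation from the corresponding Hecke eigenspace in the cohomology of modular curves (\cite{Co}, \cite{Em1}). Breuil \cite{Br} extended it to a left exact functor $V$ from smooth representations of $\GL_n(K)$ over $\F$ to smooth representations of the absolute Galois group $\Gamma_{\Qp}$.

Beyond $\GL_2(\Qp)$ it is hard to evaluate $V$ on Hecke eigenspaces, because their supersingular constituents have no explicit description. The computations in the literature concern $n=2$ and $K$ unramified, and start from the invariants under the first congruence subgroup. Here we compute $V$ by a geometric method, which applies to all $n$ and $K$.

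\subsection{The conjecture}

For a continuous representation $\rhobar:\Gamma_K\to\GL_n(\F)$ put
\[\LL(\rhobar)=\tind\Big(\bigotimes_{a=1}^{n-1}\Lambda^a\rhobar\Big),\]
where $\tind$ is tensor induction. Breuil, Herzig, Hu, Morra and Schraen conjecture that if $\pi$ is a Hecke eigenspace whose local Galois representation is $\rhobar$ (suitably normalized), then
\begin{equation}\label{conj}
V(\pi)\cong\LL(\rhobar)^{\oplus m}\quad\text{for some integer }m\ge1 .
\end{equation}
See \cite[Conj.~1.2.5]{BHHMS2} for definite unitary groups and \cite[Conj.~2.1.4.5]{BHHMS2} for completed cohomology in general.

Their main theorem \cite[Thm.~1.3.1]{BHHMS2} proves (\ref{conj}) when $n=2$, $K$ is unramified and $\rhobar$ is semisimple and strongly generic. It has been refined to multivariable $(\varphi,\cO_K^\times)$-modules in \cite{BHHMS3}, and the non-semisimple case is studied in \cite{Wa} and \cite{Be}, again for $n=2$ and $K$ unramified. For $n\ge3$ and $K=\Qp$, the contribution of the ordinary part of \cite{BH} is computed in \cite{Br}, and Marquis \cite{Mar} has examined what the conjectures imply for Z\'abr\'adi's functor.

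\subsection{Results}\label{results}

Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. Let $\mathbf G$ be a unitary similitude group as in \cite[\S I.7]{HT}. It is attached to a division algebra of degree $n$ over $F$, and has signature $(1,n-1)$ at one infinite place and $(0,n)$ at the others. Let $v\mid p$ be a place of $F$ which splits the division algebra, and $K=F_v$. Then
\[\mathbf G(\Qp)=\Qp^\times\times\GL_n(K)\times G^v\]
(the identification is normalized in \S\ref{global}). Fix a neat level $U^v$, of product form, away from the factor $\GL_n(K)$, and put
\[H^i=\varinjlim_{U_v\subseteq\GL_n(K)}H^i_{\text{\'et}}(\mathrm{Sh}_{U^vU_v,\overline F},\F).\]
Let $\mathbb T$ be the $\F$-algebra generated by the spherical Hecke operators at almost all primes and by the central subgroup $\Qp^\times\times K^\times$. Let $\m$ be a maximal ideal of $\mathbb T$ in the support of $H^*$, with residue field $\F$. To avoid a twist in the formulas, we assume that the factor $\Qp^\times$ is trivial modulo $\m$. Let $q$ be the least integer with $H^q_\m\ne0$; for generic $\m$ it is $n-1$ by \cite{CS}. We assume that
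\begin{equation}\label{typic}
H^q[\m](n-1)\cong\rhobar\otimes_\F\pi
\end{equation}
as representations of $\Gamma_K\times\GL_n(K)$, with $\dim\rhobar=n$. This is the usual way of defining $\pi$. For $n=2$ and $\m$ non-Eisenstein it follows from the congruence relation and \cite{BLR}. For results in this direction when $n\ge3$, see \cite{EG} and \cite{Liu}.

Let $\theta=(n-1,\dots,1,0)$ and let $\Delta(\theta)$ be the Weyl module of $\GL_n$ of highest weight $\theta$. It is the submodule of $\bigotimes_a\Lambda^a\mathrm{Std}$ generated by the highest weight vector. It has dimension $2^{n(n-1)/2}$, and it is irreducible if $p\ge2n-2$.

\begin{thm}\label{main}
Assume $p>n$, (\ref{typic}), and:
\begin{enumerate}[(i)]
\item for some $\gamma\in\Gamma_K$, the eigenvalues of $\Sym^n\rhobar(\gamma)$ are distinct;
\item $n=2$, or $\rhobar$ is indecomposable.
\end{enumerate}
Then there is an $\F$-vector space $M$, with trivial Galois action, such that
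\[V(\pi)\cong M\otimes_\F\tind\big(\Delta(\theta)\circ\rhobar\big).\]
\end{thm}

There is no condition on the ramification of $K$, and none relating $p$ to $d$. Irreducible $\rhobar$ are allowed. About the multiplicity we prove the following.

\begin{thm}\label{mult}
Keep the assumptions of Theorem \ref{main}. If $\pi$ contains a principal series, then $M\ne0$. If $K\ne\Qp$ and $\rhobar$ is upper triangular, then $\dim M<\infty$.
\end{thm}

For $n=2$ we have $\Delta(\theta)=\mathrm{Std}$. For $n\ge3$ the module $\Delta(\theta)$ is smaller than $\bigotimes_a\Lambda^a\mathrm{Std}$: the dimensions are $8$ and $9$ for $n=3$, and $64$ and $96$ for $n=4$. So the correct representation is the one which is mentioned, and set aside, in \cite[Rem.~1.2.6]{BHHMS2}.

\begin{cor}\label{false}
Keep the assumptions of Theorem \ref{main}, with $n\ge3$. If $\LL(\rhobar)$ has a Jordan--H\"older factor of multiplicity one, then (\ref{conj}) fails for $\pi$.
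\end{cor}

The last condition holds, for instance, if $K=\Qp$ and $\Sym^{n(n-1)/2}\rhobar(\gamma)$ has distinct eigenvalues for some $\gamma$.

These results fall short of a complete corrected form of (\ref{conj}) in three ways. We do not prove $0<\dim M<\infty$ outside the cases of Theorem \ref{mult}. We do not treat non-generic $\rhobar$, nor decomposable $\rhobar$ when $n\ge3$. Finally, we do not transfer the result to definite unitary groups. In particular Theorem \ref{main} covers all the $\rhobar$ of \cite[Thm.~1.3.1]{BHHMS2}, but does not formally imply that theorem.

We sketch the proof. Breuil's construction uses one character of the unipotent radical $N$ of the Borel subgroup. Letting this character vary gives an \'etale sheaf, of which $V(\pi)$ is a stalk (\S\ref{sec2}). A nondegenerate character of $N$ determines $n-1$ divisors $D_1,\dots,D_{n-1}$ of degree $d$ on the Fargues--Fontaine curve, and our sheaf is a Whittaker coefficient on the space of such divisors. Through the Igusa stack, (\ref{typic}) becomes a Hecke eigenvalue relation, valid at the trivial bundle only. A Pieri rule converts it into relations between a few neighbouring Whittaker coefficients (\S\ref{sec3}). In \S\ref{sec4} we show that these relations suffice to determine the sheaf in codimension at most one. Where all points are distinct, each point of $D_a$ contributes a factor $\Lambda^a\rhobar$, in agreement with (\ref{conj}). Where two points meet, the stalk is cut out by the Pl\"ucker relations. Hartogs' theorem then gives all the stalks (\S\ref{sec5}). Breuil's character has $D_1=\dots=D_{n-1}$, so all the Pl\"ucker relations are imposed there.

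The Whittaker coefficients and the Pieri rule are adapted from the geometric Langlands programme, in particular from Laumon \cite{La} and Frenkel--Gaitsgory--Vilonen \cite{FGV}. The use of divisors on the Fargues--Fontaine curve to produce tensor inductions comes from \cite{Fa} and \cite{BHHMS3}. The maps of \S\ref{kernels} are instances of the Springer action \cite{Sp} and of the web calculus of \cite{CKM}, which we construct directly with $\F_p$-coefficients.

\subsection{Notation}\label{notation}

We write $G=\GL_n(K)$, $T$ for its diagonal torus, $N$ for its upper unipotent subgroup and $N_0=N\cap\GL_n(\cO_K)$. We put $\xi(x)=\mathrm{diag}(x^{n-1},\dots,x,1)$ and $N^{(k)}=\xi(p)^kN_0\xi(p)^{-k}$ for $k\in\Z$. The cyclotomic character is $\varepsilon$ and its reduction is $\omega$. We put $r=\rhobar\otimes\omega^{1-n}$, so that $H^q[\m]=r\otimes\pi$. We take $\F$ large enough to contain the eigenvalues of $r(\gamma)$.

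Let $\ell:N\to\Qp$ be a multiple of $u\mapsto\mathrm{Tr}_{K/\Qp}\sum_iu_{i,i+1}$ with $\ell(N_0)=\Z_p$, and let $N_1=N_0\cap\ker\ell$. The dual $(\pi^{N_1})^\vee$ is a module over $\F[[N_0/N_1]]=\F[[X]]$, with an action of $\Z_p^\times$ and an operator $\psi$; our conventions are those of \cite[\S2.1.1]{BHHMS2}. By \cite[\S1.2]{BHHMS2},
\[V(\pi)=\delta\otimes\varinjlim\mathbf V^\vee(D),\qquad\delta=\tind\omega^{1^2+\dots+(n-1)^2}.\]
The limit is over the continuous $\F[[X]]$-linear maps from $(\pi^{N_1})^\vee$ to \'etale $(\varphi,\Gamma)$-modules $D$ which commute with $\psi$ and $\Z_p^\times$ and whose image spans $D$.

\section{Breuil's functor as a stalk}\label{sec2}

We attach to $\pi$ an \'etale sheaf on the space of characters of $N$ and recover $V(\pi)$ from it. In this section $\pi$ may be any smooth representation of $G$.

\subsection{The sheaf $\cV_\pi$}

Let $\cY$ be the v-sheaf on perfectoid spaces over $\F_p$ whose points over $(R,R^+)$ are the continuous characters $\eta:N\to1+R^{\circ\circ}$. Given $\eta$, let $u\in N$ act on $\pi\widehat\otimes_{\F_p}R$ by $u\otimes\eta(u)$. Put $\Phi=\xi(p)\otimes\varphi$, where $\varphi$ is the Frobenius of $R$. Since $\eta(\xi(p)u\xi(p)^{-1})=\eta(u)^p$, the operator $\sF=\sum_{u\in N_0/N^{(1)}}u\Phi$ acts on the $N_0$-invariants. We define a v-sheaf on $\cY$ by
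\[\cV_\pi(R,\eta)=(\pi\widehat\otimes_{\F_p}R)^{N_0,\,\sF=1}.\]

\begin{lem}\label{etale}
There are natural isomorphisms
\[\cV_\pi(R,\eta)\cong(\pi\otimes R/R^{\circ\circ})^{N_0,\,\sF=1}\cong\Big(\varinjlim_k(\pi\otimes R/R^{\circ\circ})^{N^{(-k)}}\Big)^{\Phi=1},\]
where the transition maps are corestrictions. The sheaf $\cV_\pi$ is \'etale and $T$-equivariant, and the zero locus of any section is open and closed.
\end{lem}

\begin{proof}
A section $v$ of norm $<1$ is zero, because $v=\sF^kv$ tends to $0$. So the first map is injective. To see that it is surjective, let $v\in\pi\otimes R$ lift an element of the middle term. There is a pseudouniformizer $\varpi$ such that $v$ is fixed by $N_0$ and $\sF$ modulo $\varpi$. Put $v_k=\sum_{u\in N_0/N^{(k)}}u\Phi^kv$. Modulo $\varpi^{p^k}$, this vector is independent of the representatives, fixed by $N_0$, and equal to $v_{k+1}$ and to $\sF v_k$. The limit of the $v_k$ is the required section.

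The maps $\Phi^k$ identify the inductive system in the statement with the system of $N_0$-invariants with transition maps $\sF$. This gives the second isomorphism. The limit may be taken over all compact open subgroups of $N$, which gives the action of $T$.

The zero locus of a section is closed. It is open because a section which vanishes at a point has norm $<1$ nearby. The middle term commutes with cofiltered limits of affinoid perfectoid spaces. So to prove that $\cV_\pi$ is \'etale it remains to check that $\cV_\pi(C)=\cV_\pi(C')$ for an extension of algebraically closed fields. A section over $C'$ comes from the perfection of a connected affinoid of finite type over $C$. There it agrees with a constant section at a $C$-point, hence everywhere.
\end{proof}

\subsection{Comparison with $V$}

The character $\eta_0(u)=(1+X)^{-\ell(u)}$ defines a map $\Spd\F_p((X^{1/p^\infty}))\to\cY$. It is equivariant for $\Qp^\times$, acting on $\cY$ through $\xi$. So $\cV_\pi$ gives an \'etale sheaf on the quotient $\Div_{\Qp}=\Spd\Qp/\varphi^\Z$.

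\begin{prop}\label{compare}
This sheaf is the one attached to the representation $V(\pi)\otimes\delta^{-1}$ of $\Gamma_{\Qp}$.
\end{prop}

\begin{proof}
Since $\Phi=1$ on $\cV_\pi$, the descent datum along $\varphi$ is the canonical one. So we must compute the stalk $\cV_\pi(\mathbb C_p^\flat,\eta_0)$, on which $g\in\Gamma_{\Qp}$ acts by $\xi(\varepsilon(g))\otimes g$.

A vector $v\in\pi\widehat\otimes\mathbb C_p^\flat$ is the same as a continuous additive map $\lambda_v:\pi^\vee\to\mathbb C_p^\flat$. It is fixed by $N_0$ if and only if $\lambda_v$ comes from an $\F_p[[X]]$-linear map on $(\pi^{N_1})^\vee$. It is then fixed by $\sF$ if and only if
\begin{equation}\label{fix}
\lambda_v(f)=\sum_{i=0}^{p-1}(1+X)^{-i}\,\varphi\big(\lambda_v(\psi((1+X)^if))\big)\quad\text{for all }f .
\end{equation}
In an \'etale $(\varphi,\Gamma)$-module one has $x=\sum_i(1+X)^{-i}\varphi\psi((1+X)^ix)$. So every map $(\pi^{N_1})^\vee\to D$ as in \S\ref{notation} embeds $\mathbf V^\vee(D)=\Hom_{\F_p((X)),\varphi}(D,\mathbb C_p^\flat)$ into the stalk. These embeddings are equivariant and compatible with the transition maps.

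Conversely, the stalk is a smooth representation by Lemma \ref{etale}. Let $V_0$ be a finite-dimensional subrepresentation and write $V_0=\mathbf V^\vee(D)$. The $\lambda_v$ for $v\in V_0$ define a continuous $\Z_p^\times$-equivariant map
\[\lambda:(\pi^{N_1})^\vee\longrightarrow\Hom_{\ker\varepsilon}(V_0,\mathbb C_p^\flat)\]
which satisfies (\ref{fix}). The target, with its sup norm, is the completion of $\bigcup_k\varphi^{-k}D$. The image of $\lambda$ is compact, so it lies within a distance $c<1$ of some $\varphi^{-k}D$. Applying (\ref{fix}) $j\ge k$ times shows that it lies within a distance $c^{p^j}$ of $D$. Hence it lies in $D$, and (\ref{fix}) says that $\lambda$ commutes with $\psi$. By (\ref{fix}) again, the span $D'$ of the image is contained in the span of $\varphi(D')$, so $D'$ is an \'etale submodule. No nonzero $v\in V_0$ vanishes on $D'$. Thus $D'=D$, and $V_0$ comes from $V(\pi)\otimes\delta^{-1}$.
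\end{proof}

\section{Whittaker coefficients}\label{sec3}

We realize $\cV_\pi$ as a Whittaker coefficient on the stack of vector bundles on the Fargues--Fontaine curve. We then deduce from (\ref{typic}) the relations of Proposition \ref{package}.

\subsection{Coefficients}\label{coeff}

Fix a complete algebraically closed nonarchimedean field $C$ of characteristic $p$. From now on all v-stacks are base changed to $C$. We may enlarge $C$ freely, so statements about geometric points will be checked at $C$-points.

We use Mann's categories of solid almost $\cO^+/\varpi$-modules \cite{Ma}, with unit object $\one$. Here $\varpi\in C$ is a pseudouniformizer, and all our objects are defined compatibly for all $\varpi$. We write $\langle m\rangle=(m)[2m]$. We need the following facts.

\begin{enumerate}[(a)]
\item The functor $f_!$ exists for $p$-fine maps. These include the bdcs maps of \cite{Ma}, and the maps which become bdcs on a $p$-cohomologically smooth cover of the source. It satisfies composition, base change and the projection formula, and commutes with colimits. It is $f_*$ for $f$ proper, and is left adjoint to $f^*$ for $f$ \'etale. Smooth maps of analytic adic spaces over $\Qp$ are $p$-cohomologically smooth. See \cite[Thms.~1.2.4, 1.2.6]{Ma} and \cite[\S1.3]{HM}.
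\item An overconvergent \'etale complex $A$ of $\F_p$-sheaves gives an object $A\otimes\one$ with a Frobenius structure \cite[Thm.~1.2.7]{Ma}. For constant coefficients, this commutes with direct images along proper smooth maps in characteristic $0$, by the primitive comparison theorem \cite[Thm.~5.1]{Sc}. In particular we have the projective bundle formula, and Chern classes, for vector bundles on untilts in characteristic $0$.
\item There is an excision triangle for every closed subset stable under generization. Indeed, in a totally disconnected space such a subset is an intersection of open and closed subsets.
\item For a profinite group $H$ of finite $p$-cohomological dimension, $f_!$ for $S/H\to S$ is $R\Gamma(H,-)$ \cite[\S1.3]{HM}. The trivial representation of $N$ is the colimit of the compact inductions of the trivial representations of the $N^{(-k)}$. Hence $f_!$ for $S/N\to S$ is $\varinjlim_kR\Gamma(N^{(-k)},-)$, the limit being along corestrictions. The same holds for $\Qp=\bigcup_kp^{-k}\Z_p$.
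\item Discrete objects are complexes of ordinary sheaves of almost modules. They have a $t$-structure, and their vanishing can be checked at geometric points \cite[\S1.2, \S3.3]{Ma}. Bounded below discrete objects are preserved by proper direct images, by extension by zero from the complements in (c), and by the functors in (d).
\end{enumerate}

The next lemma replaces the vanishing of the cohomology of an Artin--Schreier sheaf; compare \cite{ALB} for $\ell$-adic coefficients.

\begin{lem}\label{vanish}
Let $\epsilon,\zeta\in1+C^{\circ\circ}$ with $\epsilon\ne1$ and $\zeta\notin\epsilon^{\Qp}$. Let $a\in\Qp$ act on the perfectoid open disc $\mathbb B=\{|z-1|<1\}$ by $z\mapsto\epsilon^az$. Let $\cP$ be the invertible module on $\mathbb B/\Qp$ given by the character $a\mapsto\zeta^a$. Then $R\Gamma_c(\mathbb B/\Qp,\cP)=0$.
\end{lem}

\begin{proof}
By excision in the perfected projective line, $R\Gamma_c(\mathbb B,\one)$ is concentrated in degree $1$, where it is free on the $(z-1)^{-i}$ with $i\in\Z[1/p]_{>0}$. Let $H_s$ be the span of those with $i\in p^{-s}\Z$. The part of $H_s$ with $i\le p^m$ also has the basis
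\[z^b/(z^{p^m}-1),\qquad b\in p^{-s}\Z,\quad0\le b<p^m .\]
For fixed $a$ and large $m$ we have $\epsilon^{ap^m}\equiv1$ modulo $\varpi$, so these are eigenvectors for $a$ with eigenvalues $\epsilon^{ab}$. On the compact set $p^{-s}\Z_p$ the function $|\epsilon^b\zeta-1|$ has a positive minimum $c_s$. So the cohomology of $p^{-k}\Z_p$ with values in the twist of $H_s$ by $\zeta$ is killed by the elements of absolute value $c_s^{1/p^k}$. Its colimit over $k$ is almost zero, and we conclude by (d).
\end{proof}

Let $\cW$ be a discrete complex with a Frobenius structure and an action of $\mathbb T$. We put
\[\sh(\cW)=\Big(\Big(\varinjlim_\varpi\ \varpi^{-1}C^{\circ\circ}\otimes_{\cO_C}\mathcal H^0(\cW)\Big)_\m[\m]\Big)^{\varphi=1}.\]
(For $\cW=\one$ the inductive limit is $\cO/\cO^{\circ\circ}$.) This is a v-sheaf of $\F$-vector spaces, whose value at a $C$-point is its stalk there. The functor $\sh$ is additive. It takes a triangle $\cW_1\to\cW_2\to\cW_3$ with $\mathcal H^{-1}(\cW_3)_\m=0$ to a left exact sequence.

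\subsection{The global input}\label{global}

Let $\Bun$ be the stack of rank $n$ vector bundles on the Fargues--Fontaine curve for $K$, and $\Div=\Spd K/\varphi^\Z$ the space of divisors of degree one \cite{FS}. Smooth representations of $\Gamma_K$ define \'etale sheaves on $\Div$. A \emph{modification of type $a$ at $x\in\Div$} is an inclusion $\cE'\subseteq\cE$ such that $\cE/\cE'$ is a vector bundle of rank $a$ on $x$. For a complex $\cG$ on $\Bun$, let $\sT^a_x\cG$ be obtained by pulling back along $\cE'$ and pushing forward to $(\cE,x)$. We write $\sT_x=\sT^1_x$. We identify the factor of $\mathbf G(\Qp)$ at $v$ with $G$ so that the Hodge--Tate period domain classifies the modifications $\cE'\subseteq\cO^n$ of type $1$.

\begin{prop}\label{igusa}
There is a complex $\cF$ on $\Bun$, with a Frobenius structure and an action of $\mathbb T$, with the following property. The restriction of $\sT\cF$ to $(*/G)\times\Div$ is $A\otimes\one$, where $A$ is a bounded below \'etale complex with $\mathcal H^i(A)_\m=0$ for $i<0$ and $\mathcal H^0(A)_\m[\m]=\pi\boxtimes r$.
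\end{prop}

\begin{proof}
By \cite[Thm.~I]{DHKZ} (see \cite{Zh} for the unramified case), the Shimura variety of infinite level at $p$ is the fibre product over $\Bun_{\mathbf G}$ of the period domain and of a v-stack $\mathrm{Igs}$, compatibly with Hecke operators. The absolute Frobenius of $\mathrm{Igs}$ is isomorphic to the identity, so this description descends from $\Spd K$ to $\Div$ \cite[\S8]{DHKZ}.

The stack $\Bun_{\mathbf G}$ is a product of three factors. In the first and the third, $\mathrm{Igs}$ maps to $*/\Qp^\times$ and $*/G^v$. Adding the level structures prescribed by $U^v$ at these factors gives a map $g:\mathcal I\to\Bun$. It is proper over an open substack, because the Shimura variety is proper. Put $\cF=g_!(\F\otimes\one)[q]$.

By base change, $\sT\cF$ at the trivial bundle is the cohomology of the space of points of $\mathcal I$ together with a realization of their bundle as a modification of $\cO^n$ of type $1$. This space is $\varprojlim_{U_v}\mathrm{Sh}^\diamond_{U^vU_v}/\varphi^\Z$, twisted by the $\Qp^\times$-torsor on $\Div$ which comes from the modification of the similitude line bundle. The twist has no effect on $H^q[\m]$, where $\Qp^\times$ acts trivially. We conclude by \S\ref{coeff}(b) and (\ref{typic}).
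\end{proof}

\subsection{The Pieri rule}\label{whit}

Let $\Omega$ be the pullback of $\cO(1)$ from the curve for $\Qp$. It has degree $d$. The trace, followed by the identification $H^0(\cO(1))=1+\cO^{\circ\circ}$ on the curve for $\Qp$, gives a homomorphism $H^0(\Omega)\to1+\cO^{\circ\circ}$. It identifies $H^0(\Omega)$ with the space of characters of $K$, and hence $H^0(\Omega)^{n-1}$ with $\cY$. Since $H^1(\Omega)$ vanishes v-locally, it also attaches an invertible $\cO^+$-module to every extension of $\cO$ by $\Omega$.

A \emph{shape} is a finite family $\ba=(a_j)_{j\in I}$ of integers in $[1,n]$. We call $j$ a \emph{column} of \emph{length} $a_j$. For $(x_j)\in\Div^I$ put
\[D_i=\sum_{a_j=i}x_j,\qquad\cL_i=\Omega^{n-i}(-D_i-\dots-D_n).\]
Let $f:\cN_\ba\to\Div^I$ be the stack of flags $0=\cE_0\subset\dots\subset\cE_n=\cE$ with isomorphisms $\cE_i/\cE_{i-1}\cong\cL_i$. We have $\cL_i\otimes\cL_{i+1}^{-1}=\Omega(-D_i)\subseteq\Omega$. So each $\cE_{i+1}/\cE_{i-1}$ gives an extension of $\cO$ by $\Omega$, and their sum gives an invertible module $\cP$ on $\cN_\ba$. For a complex $\cG$ on $\Bun$ we define
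\[\cW_\ba(\cG)=f_!(\cG|_{\cN_\ba}\otimes\cP).\]
We check below that $f$ is $p$-fine.

Multiplying the $i$-th isomorphism by $p^{n-i}$ is an automorphism of $\cN_\ba$ over $\Bun\times\Div^I$ which carries $\cP$ to $\cP^{\otimes p}=\varphi^*\cP$. So a Frobenius structure on $\cG$ induces one on $\cW_\ba(\cG)$. All the constructions below commute with this automorphism.

Over $\cN_\ba\times\Div$, the Grassmannian of modifications $\cE'\subseteq\cE$ of type $a$ at $x$ is the union of Schubert cells $C_J$, for $J\subseteq\{1,\dots,n\}$ with $|J|=a$. On $C_J$, the flag induced on $\cE'$ has graded pieces $\cL_i(-x)$ for $i\in J$ and $\cL_i$ for $i\notin J$. Let $q_J$ be the map from $C_J$ to the stack of flags with these graded pieces.

\begin{lem}\label{pieri}
\begin{enumerate}[(i)]
\item For the open cell $J=\{1,\dots,a\}$, the map $q_J$ is an isomorphism onto $\cN_{\ba'}$ compatible with $\cP$. Here $\ba'$ is $\ba$ with a new column of length $a$ at $x$.
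\item Let $J=\{a_j+1\}$ and restrict to $x=x_j$. Let $\ba^j$ be obtained from $\ba$ by replacing $a_j$ with $a_j+1$. Then $C_J$ is the complement of a hyperplane in a $\mathbb P^{a_j}$-bundle over $\cN_{\ba^j}$, and $q_{J!}\cP=\cP\langle-a_j\rangle$.
\item If $i\notin J$ and $i+1\in J$, then $q_{J!}\cP=0$ over the locus $x\notin D_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A fibre of $q_J$ is a Schubert cell in the Grassmannian of subspaces $\cE/\cE'\subseteq\cE'(x)/\cE'$. It is an affine space, whose coordinates are indexed by the pairs $i<i'$ with $i\notin J$ and $i'\in J$. Along this fibre, the extension $\cE_{i+1}/\cE_{i-1}$ is constant unless $i\notin J$ and $i+1\in J$. In that case it depends only on the coordinate $(i,i+1)$, and it runs through the reductions to $\Omega(-D_i)$ of a fixed extension of $\cO$ by $\Omega(x-D_i)$. If $x\in D_i$, all these reductions have the same pushout to $\Omega$. This proves (i) and (ii).

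Suppose that $x\notin D_i$ at a $C$-point. Then on the coordinate line $(i,i+1)$ the module $\cP$ is, up to a constant, the one given by the torsor $H^0(\Omega(x))\to\Omega(x)/\Omega=\mathbb A^1$. The trace reduces us to the case $K=\Qp$. Write $x$ as the divisor of $\log[\epsilon]$, and choose a section $\log[\zeta]$ of $\cO(1)$ which does not vanish at $x$. Multiplication by this section reduces our torsor to the $\Qp$-torsor $H^0(\cO(x))\to\mathbb A^1$, which is $\mathbb B\to\mathbb B/\Qp$. Now (iii) follows from Lemma \ref{vanish} and the K\"unneth formula.
\end{proof}

By (i), adding columns at a fixed $C$-point gives a smooth cover of $\cN_\ba$. After adding enough of them, all $\cL_i\otimes\cL_{i'}^{-1}$ with $i<i'$ have negative degree. The cover is then an iterated torsor under negative Banach--Colmez spaces \cite[\S II.3]{FS}, so it is bdcs over $\Div^I$. This shows that $f$ is $p$-fine.

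The complex $\cW_\ba(\sT\cdots\sT\cG)$ is the compactly supported cohomology of a stack of chains of modifications $\cE^{\mathrm{last}}\subseteq\dots\subseteq\cE$. We write $\cW_\ba^{\le m}(\sT\cdots\sT\cG)$ for that of the open substack $\cE^{\mathrm{last}}+\cE_m=\cE$. Equivalently, at each step we keep only the cells with $J\subseteq\{1,\dots,m\}$.

\subsection{Three maps between Hecke kernels}\label{kernels}

Consider chains of modifications of types $a_1,\dots,a_k$, and the map which forgets the intermediate bundles. Let $\cS_{a_1,\dots,a_k}$ be the direct image of $\F_p$ under this map. It is the kernel of $\sT^{a_1}\cdots\sT^{a_k}$. A map between such kernels induces maps between the corresponding Whittaker coefficients, truncated or not.

\emph{The maps $P$ and $\iota$.} Let $1\le a<n$, and consider chains $\cE''\subseteq\cE'\subseteq\cE$ of types $(a,1)$ at a single point $x$. Put $Q=\cE/\cE'$ and $L=\cE'/\cE''$. The locus $Z$ where $\cE''\subseteq\cE$ is of type $a+1$ is the zero locus of the natural map $Q(-x)\to L$. Forgetting $\cE'$ is injective outside $Z$, and is a $\mathbb P^a$-bundle on $Z$. Restriction to $Z$, followed by integration along $\mathbb P^a$, gives
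\[P:\cS_{a,1}\longrightarrow\cS_{a+1}\langle-a\rangle .\]
The class $c_a(Q(-x)^\vee\otimes L)$ vanishes outside $Z$, so it lifts to a class supported on $Z$. We choose the lift on the stack classifying a rank $n$ bundle on $x$ with a subbundle of rank $a$ and a quotient line. It is then unaffected by modifications at other points. Pullback to $Z$, followed by this class divided by $(-1)^a(a+1)$, gives
\[\iota:\cS_{a+1}\langle-a\rangle\longrightarrow\cS_{a,1}.\]
On a fibre $\mathbb P^a$ the bundle $Q^\vee\otimes L$ is the cotangent bundle, whose top Chern class has degree $(-1)^a(a+1)$. Hence $P\iota=1$.

\emph{The map $\tau$.} Consider chains of type $(1,1)$ at two points $x_0,x_1$, taken in either order. The two stacks of chains have the same image $Y$ in the stack of pairs. Both are isomorphic to $Y$ over the open substack $j:Y^\circ\to Y$ where the pair is not of type $2$, and both are $\mathbb P^1$-bundles over its complement. Let $L_0$ be the line bundle given by the step at $x_0$ in the first order. In the second order, the step at $x_0$ gives a line bundle which agrees with $L_0(-x_1)$ over $Y^\circ$. By the projective bundle formula, the unit and the Chern class identify each of the two kernels with the pushout of
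\[\F_p\xleftarrow{\ c_1(L_0)\ }j_!\F_p\langle-1\rangle\longrightarrow\F_p\langle-1\rangle .\]
This gives an isomorphism $\tau$ between them, which is the obvious one over $Y^\circ$. At a geometric point with $x_0=x_1$, it is an automorphism of $\cS_{1,1}$. It fixes the unit and sends the Chern class $h_0$ of the first step to the Chern class $h_1$ of the second.

\begin{lem}\label{web}
Work at a geometric point where all the modifications are at the same divisor.
\begin{enumerate}[(i)]
\item We have $P\tau=-P$ on $\cS_{1,1}$.
\item Restrict to the locus where the total quotient is generated by $a+1$ elements. Then the composite
\[\cS_{a+1,1}\langle-a\rangle\xrightarrow{\ \iota\ }\cS_{a,1,1}\xrightarrow{\ \tau\ }\cS_{a,1,1}\xrightarrow{\ P\ }\cS_{a+1,1}\langle-a\rangle\]
is multiplication by $1/(a+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The map $P$ is the projection to $\mathcal H^2$, and $h_0+h_1=0$ on each $\mathbb P^1$.

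(ii) On this locus a chain $\cE'''\subseteq\cE''\subseteq\cE$ of type $(a+1,1)$ has $\cE''=\cE'''+\cE(-x)$. So $\cS_{a+1,1}$ is the constant sheaf on a closed subset, and we can compute on stalks. Fix $\cE'''\subseteq\cE$. Let $Y_2$ be the space of intermediate chains $(\cE'',\cE')$ of type $(a,1,1)$, and let $Y_1$ be its image under $(\cE'',\cE')\mapsto\cE'$.

The action of $\tau$ on $H^*(Y_2)$ is linear over $H^*(Y_1)$. A symmetric polynomial in $h_0,h_1$ has integral zero along the $\mathbb P^1$-bundle inside $Y_2\to Y_1$, so it comes from $H^*(Y_1)$. Writing $h_0^k=u+vh_0$ with $u,v$ symmetric, we get $\tau(h_0^k)=h_1^k$. Hence
\[\tau\,c_a(Q^\vee\otimes\cE'/\cE'')=c_a(Q^\vee\otimes\cE''/\cE''').\]
Finally $P$ is integration over the $\mathbb P^a$ on which $\cE''=\cE'''+\cE(-x)$. There $\cE''/\cE'''$ is constant, and $c_a(Q^\vee)$ has degree $(-1)^a$.
\end{proof}

\subsection{The sheaves $\cV$, $\cV^0$ and $\cV^j$}\label{sheaves}

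Choose a finite Galois extension $K'/K$ on which $r$ and $\omega$ are trivial. Let $W$ be the relative Weil group, an extension of $\Gal(K'/K)$ by $K'^\times$. By Lubin--Tate theory, the $W$-torsor $\DD\to\Div$ given by the maximal abelian extension of $K'$ is a perfectoid punctured open disc over $C$. Over $\DD$ the bundle $\cO(x)$ is identified with $\cO(1)$. We regard sheaves on $\Div^I$ as $W^I$-equivariant sheaves on $\DD^I$, and we write $W_j$ for the $j$-th factor of $W^I$. Two coordinates \emph{meet} if they lie in the same $W$-orbit. A coordinate is \emph{isolated} if it meets no other.

From now on $\ba=(a_j)_{j\in I}$ is the shape with $d$ columns of each length $1,\dots,n-1$. Let $\ba^0$ be $\ba$ with an extra column $0$ of length $1$, and let $\ba^j$ be as in Lemma \ref{pieri}(ii).

For the shape $\ba$, all the $\cL_i$ are trivial over $\DD^I$. So the inclusions $\Omega(-D_i)\subseteq\Omega$ define a map $\DD^I\to H^0(\Omega)^{n-1}=\cY$. The stack $\cN_\ba$ becomes $\DD^I/N$, the module $\cP$ is the universal character, and the automorphism of \S\ref{whit} is induced by $\xi(p)$. Proposition \ref{igusa}, \S\ref{coeff}(d) and Lemma \ref{etale} therefore give
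\begin{equation}\label{eigen}
\sh(\cW_\ba(\sT_{x_0}\cF))=r\boxtimes\cV_\pi|_{\DD^I}.
\end{equation}
By Lemma \ref{pieri}, $\cW_{\ba^0}(\cF)$ and $\cW_{\ba^j}(\cF)\langle-a_j\rangle$ are contributions of cells to $\cW_\ba(\sT_{x_0}\cF)$. So they are discrete by \S\ref{coeff}(e), and so are the truncated coefficients used below, which are built from them. Let $\nu=\boxtimes_{j\in I}\,\omega^{-a_j(a_j-1)/2}$ and put
\[\cV=\nu\otimes\cV_\pi|_{\DD^I},\qquad\cV^0=\nu\otimes\sh(\cW_{\ba^0}(\cF)),\qquad\cV^j=\nu\otimes\sh(\cW_{\ba^j}(\cF)\langle-a_j\rangle).\]
The Tate twist in $\cV^j$ is taken at $x_j$. We omit $\nu$ from the notation in what follows.

\begin{prop}\label{package}
\begin{enumerate}[(i)]
\item Each of $\cV,\cV^0,\cV^j$ is equivariant under the permutations of the columns of equal length in its shape. A transposition acts trivially on the stalks at its fixed points.
\item There is a map $\cV^0\to r\boxtimes\cV$ which is an isomorphism where $x_0$ is isolated.
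\item Over the locus of $\DD^I$ where $x_j$ is isolated, this map is part of an exact sequence
\[0\longrightarrow\cV^0|_{x_0=x_j}\longrightarrow r\otimes\cV\xrightarrow{\ P_j\ }\cV^j\longrightarrow0,\]
and $P_j$ has a section $\iota_j$. These maps are $W^I$-equivariant, with $W_j$ acting on $r$. The map $P_j$ extends to the locus where $x_j$ meets no longer column.
\item If $a_j=n-1$, then $\cV^j$ is pulled back from $\DD^{I\setminus j}$, and $W_j$ acts on it by a character.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The stacks $\cN$ depend only on the divisors $D_i$. The twist $\nu$ is chosen so that the total twist at a column depends only on its length.

(ii) Apply Lemma \ref{pieri} to (\ref{eigen}). The map comes from the open cell, and the other cells contribute nothing where $x_0$ is isolated.

(iii) Put $a=a_j$ and restrict to $x_0=x_j$. If $x_j$ meets no longer column, the cells $\{k\}$ with $k>a+1$ contribute nothing. Restriction to the cell $\{a+1\}$ then defines $P_j$. If $x_j$ is isolated, the open cell is the only other one which contributes, and we get a triangle. It remains to split it.

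Let $\bb$ be $\ba$ without the column $j$. Suppose only that $x_j$ meets no other column of length $\le a$. By Lemma \ref{pieri},
\begin{equation}\label{trunc}
\cW_\bb^{\le a+1}(\sT^a_{x_j}\sT_{x_j}\cF)=\cW_\ba^{\le a+1}(\sT_{x_j}\cF),\qquad\cW_\bb^{\le a+1}(\sT^{a+1}_{x_j}\cF)=\cW_{\ba^j}(\cF).
\end{equation}
Over the open cell of $\sT^a_{x_j}$, the truncated locus $Z$ of \S\ref{kernels} is exactly the cell $\{a+1\}$. So $P$ induces the restriction to that cell, followed by the isomorphism of Lemma \ref{pieri}(ii). Thus $\iota$ gives the section.

(iv) In the shape $\ba^j$ the column $j$ has length $n$, and its only effect is to twist $\cE$ by $\cO(-x_j)$. Over $\DD$ this line bundle is constant, and $W_j$ acts on it through $K^\times$. So $W_j$ acts on $\cV^j$ through the action of scalar automorphisms on $\cF$. This action commutes with $P_j$, and on $r\otimes\cV$ it is given by the central character of $\pi$.
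\end{proof}

\section{The sheaf $\cV$ in codimension at most one}\label{sec4}

We determine $\cV$ where all the coordinates are isolated (Proposition \ref{exterior}), and where exactly two of them meet (Proposition \ref{two}). Except in \S\ref{split}, we assume that $r$ is indecomposable. As $r(\gamma)$ has distinct eigenvalues, this means that $\End_W(r)=\F$.

\subsection{Constant sheaves}

Let $\DD^I_\circ$ be the locus where all the coordinates are isolated. The projection $\DD^I_\circ\to\DD_\circ^{I\setminus j}$ is the perfection of a smooth surjection. Its geometric fibres are punctured discs with a closed set of classical points removed, so they are connected. Hence pullback of \'etale sheaves along it is fully faithful. We say that a sheaf is \emph{constant in $x_j$} if its restriction to $\DD_\circ^I$ is such a pullback. This property passes to direct summands. If an equivariant sheaf is constant in $x_j$, then $W_j$ acts on it by sheaf automorphisms.

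\begin{lem}\label{const}
A sheaf which is constant in $x_j$ for every $j\in J$ is pulled back from $\DD_\circ^{I\setminus J}$.
\end{lem}

\begin{proof}
Let $\cG$ be constant in $x_i$ and in $x_j$, and let $\cG'$ be its descent along $x_i$. It is enough to show that $\cG'$ is constant in $x_j$. For $c\in\DD(C)$, consider the open set where no coordinate meets $c$. There $\cG'=\cG|_{x_i=c}$, which descends along $x_j$. These open sets cover $\DD_\circ^{I\setminus i}$, and their finite intersections have connected fibres along $x_j$. So the descents glue.
\end{proof}

Suppose that $\cG$ is a sheaf on $\DD^I$ which is constant in $x_i$. Consider a point where $x_i=x_j$ and no other coordinates meet. A germ of $\cG$ at this point restricts to $\DD_\circ^I$, and so gives a germ of the descent of $\cG$ along $x_i$. We call this map \emph{generization}, and we denote its image by $\cG_{ij}$. We use the same letter for a sheaf on $\DD^I_\circ$ and its descents, so that $\cG_{ij}\subseteq\cG$.

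Fix a column of length one and call it $1$. By Proposition \ref{package}(i) and (ii), the sheaf $\cV^0=r\boxtimes\cV$ is constant in $x_0$ and in $x_1$. It carries an involution $\tau$ which exchanges the actions of $W_0$ and $W_1$. So $\cV$ is constant in $x_1$. It is $r$-isotypic for $W_1$, since this property passes to direct summands when $\End_W(r)=\F$. We can therefore write
\[\cV=r\otimes\cR,\qquad\cV^j=r\otimes\cQ^j\ \ (j\ne1),\qquad\tau=\mathrm{swap}\otimes\tau'\ \text{ on }\ r\otimes r\otimes\cR ,\]
where $W_1$ acts on the displayed factor $r$ of $\cV$ and $\cV^j$. Maps which commute with $W_1$ commute with all the endomorphisms of this factor.

Proposition \ref{package}(iii) gives the following relations, for $j\ne1$ in the first line and for distinct $i,j,j'$ in the second:
\begin{gather}
\ker P_j=\cV^0_{0j}=\tau(r\otimes\cV_{1j}),\qquad P_j(r\otimes\cV_{1j})\subseteq\cV^j_{1j},\label{ker}\\
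P_i(r\otimes\cV_{jj'})=\cV^i_{jj'},\qquad\iota_i(\cV^i_{jj'})\subseteq r\otimes\cV_{jj'}.\label{spect}
\end{gather}

\subsection{Two relations}

\begin{prop}\label{rel1}
Let $a_i<a_j$ and assume that $\cV$ is constant in $x_i$. Then
\[\cV^i_{ij}=P_i\big((r\otimes\cV_{ij})\cap\ker P_j\big).\]
\end{prop}

\begin{proof}
Let $z$ be a point where $x_i=x_j$ and no other coordinates meet. We first claim that $\cW_{\ba^j}(\cF)\langle-a_j\rangle$ has no cohomology in negative degrees at $z$ after localizing at $\m$, and that generization is injective on $\cV^j_z$. Both statements hold at points where $x_j$ is isolated, by the splitting in Proposition \ref{package}(iii) and by Lemma \ref{etale}. If $a_j<n-1$, we reach such a point by exchanging $j$ with another column of length $a_j+1$. If $a_j=n-1$, we move $x_j$, using the proof of Proposition \ref{package}(iv). This proves the claim.

Let $\cG=\sh(\cW_\ba^{\le a_i+1}(\sT_{x_i}\cF))$. It maps to $r\otimes\cV$, isomorphically on $\DD^I_\circ$. At $z$ only the cells $\{1\}$, $\{a_i+1\}$ and $\{a_j+1\}$ contribute to (\ref{eigen}). By the claim, the image of $\cG_z$ under generization is therefore $(r\otimes\cV_{ij})\cap\ker P_j$. On the other hand, (\ref{trunc}) holds near $z$ for the column $i$. So $P_i$ extends near $z$ to a split surjection $\cG\to\cV^i$.
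\end{proof}

\begin{prop}\label{rel2}
We have $\ker P_1=\ker(\tau-1)$. For $j\ne1$, the operator $P_j\tau\iota_j$ acts on $\cV^j_{1j}$ by the scalar $1/(a_j+1)$.
\end{prop}

\begin{proof}
Near $x_0=x_1$, the sheaf $r\boxtimes\cV$ is the Whittaker coefficient of $\sT_{x_1}\sT_{x_0}\cF$ for the shape without the column $1$. The map $\tau$ of \S\ref{kernels} extends our involution $\tau$ across $x_0=x_1$. So $P_1\tau=-P_1$ by Lemma \ref{web}(i). Moreover $\ker P_1=\cV^0_{01}$ is fixed by $\tau$. As $p$ is odd, this proves the first assertion.

For the second, put $a=a_j$ and let $\bb$ be $\ba$ without the columns $1$ and $j$. Work near a point where $x_0=x_1=x_j$ and no other coordinates meet, and consider
\[\cG=\sh\big(\cW_\bb^{\le a+1}(\sT^a_{x_j}\sT_{x_0}\sT_{x_1}\cF)\big).\]
Where $x_1$ is isolated, $\sT_{x_1}$ commutes with the other two functors and only its open cell contributes. So there $\cG=r\boxtimes\cV$. The map $\tau$ of \S\ref{kernels} identifies $\cG$ with its pullback under the exchange of $x_0$ and $x_1$, and it extends our involution.

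Along $x_0=x_j$, the maps $P$ and $\iota$ relate $\cG$ to the sheaf given by $\cW_\bb^{\le a+1}(\sT^{a+1}_{x_j}\sT_{x_1}\cF)\langle-a\rangle$. This sheaf is $\cV^j$, even at $x_1=x_j$, because the truncation removes the cell $\{a+2\}$. The maps $P$ and $\iota$ extend $P_j$ and $\iota_j$. Thus generization from the stalk of $\cV^j$ intertwines the composite of Lemma \ref{web}(ii) with $P_j\tau\iota_j$.
\end{proof}

\subsection{Weights}

We regard $\gamma$ as an element of $W$. Let $e_1,\dots,e_n$ be an eigenbasis of $r(\gamma)$, with eigenvalues $t_1,\dots,t_n$. By assumption, distinct monomials in the $t_k$ of the same degree $\le n$ have distinct values. If a sheaf is constant in $x_j$, its \emph{$j$-weights} are the eigenvalues of $\gamma_j\in W_j$. For $j\ne1$ we define $p^j_k:\cR\to\cQ^j$ and $\partial^j_k:\cQ^j\to\cR$ by
\[P_j(e_k\otimes e_l\otimes y)=e_l\otimes p^j_ky,\qquad\iota_j(e_l\otimes w)=\sum_ke_k\otimes e_l\otimes\partial^j_kw .\]
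Then
\begin{equation}\label{cliff}
P_j\tau\iota_j(e_l\otimes w)=\sum_ke_k\otimes p_l^j\tau'\partial_k^jw .
\end{equation}

\begin{prop}\label{weights}
For every column $j$, with $a=a_j$, the following hold on $\DD^I_\circ$.
\begin{enumerate}[(A)]
\item The sheaf $\cV$ is constant in $x_j$. It is the direct sum of its $j$-weight spaces $\cV_\mu$, where $\mu$ runs over the monomials of degree $a$.
\item If $t_k\nmid\mu$, then $P_j$ is injective on $e_k\otimes\cV_\mu$.
\item The sheaf $\cV$ is a direct summand of a finite sum of copies of $\cV^j$, equivariantly for the $W_{j'}$ with $a_{j'}>a$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $a$. If $a=1$ we may take $j=1$, and (A) is known. By Proposition \ref{rel2}, $P_1$ is split injective on $\bigoplus_{l\ne k}e_k\otimes e_l\otimes\cR$. This gives (B) and (C).

Let $a\ge2$ and choose a column $i$ of length $a-1$, with $i=1$ if $a=2$. Let $\sigma$ be the transposition $(i\,j)$ acting on $\cV^i$. As a summand of $r\otimes\cV$, the sheaf $\cV^i$ is constant in $x_i$, with $i$-weights of degree $a$. Applying $\sigma$ gives the same for $x_j$. So (C) for $i$ implies (A) for $j$. We now prove (B) and (C). Note that every monomial of degree $a<n$ is prime to some $t_k$.

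\emph{Case $a\ge3$.} By Proposition \ref{rel2}, the operator $P_i\tau\iota_i-1/a$ on $\cV^i$ kills $\cV^i_{1i}$. Let $w\in\cQ^i$ have $i$-weight $\mu$, with $t_k\nmid\mu$. Then $\partial_k^iw=0$ by (A) for $i$. By (\ref{cliff}), the $e_k$-component of $(P_i\tau\iota_i-1/a)(e_k\otimes w)$ is therefore $-w/a$. So $e_k\otimes\cQ^i_\mu\to\cV^i/\cV^i_{1i}$ is split injective. Applying $\sigma$, we find that
\begin{equation}\label{splitinj}
e_k\otimes\cQ^i_\mu\longrightarrow\cV^i/\cV^i_{1j}\quad\text{is split injective,}
\end{equation}
where $\mu$ is now a $j$-weight prime to $t_k$. By (\ref{spect}), the target is a summand of $r\otimes(\cV/\cV_{1j})$, which is isomorphic to $\cV^j$ by (\ref{ker}). So $\cV^i$ is a summand of a finite sum of copies of $\cV^j$. Together with (C) for $i$, this gives (C) for $j$.

For (B), let $y\in\cR$ have $j$-weight $\mu$, and suppose $p_k^jy=0$. Then $e_k\otimes\tau'y\in\cV_{1j}$ by (\ref{ker}). By (\ref{spect}), $e_k\otimes p^i_l\tau'y\in\cV^i_{1j}$ for all $l$. By (\ref{splitinj}) all the $p_l^i\tau'y$ vanish, and (B) for $i$ gives $y=0$.

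\emph{Case $a=2$.} Here $n\ge3$, so $p\ge5$. Let $\mathsf e=\iota_jP_j$, an idempotent of $r\otimes\cV$, and let $u\in\ker\mathsf e$. By (\ref{ker}) we have $P_j\tau u\in\cV^j_{1j}$. So $\mathsf e\tau\mathsf e\tau u=\frac13\mathsf e\tau u$ by Proposition \ref{rel2}. The operator $A=\frac23-\tau\mathsf e\tau$ is invertible, and $u'=(1-\tau)Au$ satisfies
\[\mathsf eu'=-\tfrac13\mathsf e\tau u-\tfrac23\mathsf e\tau u+\mathsf e\tau u=0,\qquad\tau u'=-u'.\]
So $u'\in(r\otimes\cV_{1j})\cap\ker P_j$. By Proposition \ref{rel1}, $P_1u'=2P_1Au$ lies in $\cV^1_{1j}$, and is therefore fixed by $\sigma$. This shows that $\Theta=(1-\sigma)P_1A$ factors through $P_j$.

Let $\mu$ be a $j$-weight prime to $t_k$, and let $l\ne k$. Let $\cG\subseteq e_k\otimes\cV$ be the summand on which $\gamma_1\gamma_j$ acts by $t_l\mu$. It is stable under $A$, which commutes with $\gamma_0$ and $\gamma_1\gamma_j$. The map $P_1$ is split injective on $\cG$. On $P_1\cG$, the variable $t_k$ divides the $1$-weights and does not divide the $j$-weights. On $\sigma P_1\cG$ the opposite holds. Hence $\Theta$ is split injective on $\cG$, and so is $P_j$. Since $\cG$ contains $e_k\otimes e_l\otimes\cR_\mu$ as a summand, $p_k^j$ is split injective on $\cR_\mu$. This gives (B) and (C).
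\end{proof}

By (A) and Lemma \ref{const}, the sheaves $\cV,\cV^j,\cR,\cQ^j$ are constant on $\DD_\circ^I$. We denote the corresponding representations of $W^I$ by $E,E^j,R,Q^j$.

\begin{cor}\label{sqfree}
All the $j$-weights of $E$ and of $E^j$ are squarefree. Moreover $\tau'=1$.
\end{cor}

\begin{proof}
We may assume $E\ne0$. Let $\mu$ be an $i$-weight of $E^i$, and let $a_j=a_i+1<n$. By symmetry $\mu$ is a $j$-weight of $E^i$, hence of $E$. By (B), $t_k\mu$ is a $j$-weight of $E^j$ for every $t_k\nmid\mu$.

We iterate this up to a fixed column $j$ of length $n-1$. Starting from the weight $t_1t_2$ of $E^1$, we find that $t_1\cdots t_n$ is a $j$-weight of $E^j$. Starting from a weight which is not squarefree, we would find a second one. This contradicts Proposition \ref{package}(iv). The assertion for $E$ follows by (B). Finally $P_1$ kills $e_k\otimes e_k\otimes R$, so $\tau'=1$ by Proposition \ref{rel2}.
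\end{proof}

\subsection{Exterior powers}

\begin{prop}\label{exterior}
There are a representation $M$ of $W^I$ and equivariant isomorphisms
\[E\cong M\otimes\bigotimes_{i\in I}\Lambda^{a_i}r,\qquad E^j\cong M\otimes\Lambda^{a_j+1}r\otimes\bigotimes_{i\ne j}\Lambda^{a_i}r,\]
under which $P_j$ is the exterior product on the factor $j$. The subsheaf $\cV_{jj'}$ is stable under $\End(\Lambda^{a_i}r)$ for $i\ne j,j'$.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix $j\ne1$ and drop it from the notation. Put $a=a_j$ and $\alpha=1/(a+1)$. By Corollary \ref{sqfree} we can index weights by subsets, so that $R=\bigoplus_{|J|=a}R_J$ and $Q=\bigoplus_{|J|=a+1}Q_J$. The map $p_k$ is zero on $R_J$ if $k\in J$, and injective otherwise.

Suppose $\sum_mp_my_m=0$. Then $\sum_me_m\otimes p_ly_m$ lies in $\cV^j_{1j}$ by (\ref{ker}). So Proposition \ref{rel2} and (\ref{cliff}) give
\begin{equation}\label{key}
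\sum_mp_m\partial_kp_ly_m=\alpha\,p_ly_k\qquad\text{for all }k,l.
\end{equation}
First take $y_k=y\in R_J$ with $k\in J$, and the other $y_m$ zero. We get $p_k\partial_kp_ly=\alpha p_ly$. So for $|J'|=a+1$, the maps $p_k:R_{J'\setminus k}\to Q_{J'}$ with $k\in J'$ all have the same image. As $P$ is surjective, they are bijective, and $\partial_k=\alpha p_k^{-1}$ on $Q_{J'}$.

Next let $y\in R_J$, $m\in J$, and let $k\ne l$ lie outside $J$. Take $y_k=y$ and $y_m=-p_m^{-1}p_ky$. Since $\partial_kp_ly=0$, relation (\ref{key}) becomes
\begin{equation}\label{hexagon}
p_mp_k^{-1}p_lp_m^{-1}p_ky=-p_ly .
\end{equation}
The maps $e_k\wedge(-):\Lambda^ar\to\Lambda^{a+1}r$ satisfy the same identity.

Consider the hypersimplex, the polytope whose vertices are the subsets $J'$ of size $a+1$. To the edge from $J\cup k$ to $J\cup l$ attach the isomorphism $p_lp_k^{-1}$, divided by the sign which it has in the exterior algebra. The $2$-faces are triangles of two kinds, $\{J\cup k,J\cup l,J\cup m\}$ and $\{J''\setminus k,J''\setminus l,J''\setminus m\}$. The monodromy is trivially $1$ around the first kind, and is $1$ around the second kind by (\ref{hexagon}). The $2$-skeleton of a polytope is simply connected. So there are isomorphisms $R\cong\Lambda^ar\otimes M_j$ and $Q\cong\Lambda^{a+1}r\otimes M_j$ under which $p_k$ is $e_k\wedge(-)$ and $\alpha^{-1}\partial_k$ is the contraction with $e_k^*$.

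\emph{Step 2.} We obtain an action on $E$ of the algebra $\mathcal A_j=\End(\Lambda^{a_j}r)$, which is generated by the $\partial^j_kp^j_l$. We also have the action of $\mathcal A_1=\End(r)$, which commutes with it. The stability of $\cV_{jj'}$ under $\mathcal A_i$ follows from (\ref{spect}) if $i\ne1$. For $i=1$ it holds because $\cV$ is constant and $r$-isotypic in $x_1$ wherever $x_1$ is isolated, by the argument preceding (\ref{ker}).

In particular, for distinct $i,j\ne1$, the algebra $\mathcal A_i$ preserves the $j$-weight spaces and the kernel of $P_j$. So it acts on all the spaces $R_J$ and $Q_{J'}$ of the column $j$, commuting with the $p_k^j$. It therefore acts through $\End(M_j)$. Thus the matrix algebras $\mathcal A_j$ commute with each other, which gives the tensor decompositions.

An element $g\in W_j$ commutes with $\mathcal A_i$ for $i\ne j$. Since $r(g)\otimes g$ commutes with $\iota_jP_j$, conjugation by $g$ acts on $\mathcal A_j$ as conjugation by $\Lambda^{a_j}r(g)$. So $g$ is the tensor product of $\Lambda^{a_j}r(g)$ and an automorphism of $M$.
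\end{proof}

\subsection{The Pl\"ucker relations}

For $a\le b$, let $\Delta_{a,b}\subseteq\Lambda^ar\otimes\Lambda^br$ be the Weyl module, that is, the algebraic submodule generated by $e_{[a]}\otimes e_{[b]}$, where $e_{[a]}=e_1\wedge\dots\wedge e_a$. Let $i_k$ be the contraction with $e_k^*$. Then $\Delta_{a,b}$ is the kernel of
\[\kappa=\sum_ki_k\otimes(e_k\wedge-):\Lambda^ar\otimes\Lambda^br\longrightarrow\Lambda^{a-1}r\otimes\Lambda^{b+1}r .\]
Indeed, $\kappa$ is the raising operator of an action of $\mathrm{SL}_2$ on $\Lambda(r\oplus r)$ with weights at most $n<p$. So it is surjective, and its kernel has the same dimension as in characteristic $0$.

Let $a<b$, and let $P',P''$ be the exterior products on $r\otimes\Lambda^ar\otimes\Lambda^br$ with the second and third factors. Then
\begin{equation}\label{linalg}
P'\big((r\otimes\Delta_{a,b})\cap\ker P''\big)=\Delta_{a+1,b}.
\end{equation}
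The inclusion $\subseteq$ follows from $\kappa P'=P''-P'(1\otimes\kappa)$. For the other one, the left side is an algebraic submodule. It contains $P'(\sum_ke_k\otimes i_ke_{[a+1]}\otimes e_{[b]})=(a+1)e_{[a+1]}\otimes e_{[b]}$.

For two columns of lengths $a\le b$ in $E$ or $E^i$, we call \emph{standard} the tensor product of $\Delta_{a,b}$ with all the other factors.

\begin{prop}\label{two}
For all $j\ne j'$, the subsheaf $\cV_{jj'}$ is the standard subspace of $E$. The group $W^I$ acts trivially on $M$. The permutations of columns of equal length act on $E$ by permuting the factors $\Lambda^{a_j}r$, and trivially on $M$.
\end{prop}

\begin{proof}
We start with an observation. Suppose that two columns of $E$ or $E^i$ have the same length $a$, and that their generization subspace is standard. Then their transposition $\sigma$ is the swap of the two factors. Indeed, $\sigma\circ\mathrm{swap}$ preserves the weights in both columns, and it fixes the standard subspace by Proposition \ref{package}(i). It remains to see that $\Delta_{a,a}$ has a nonzero projection to every line $\F\,e_J\otimes e_{J'}$. Over $\overline\F$ it contains $w\otimes w$ for every decomposable $w$, and we can choose $w$ with no zero coordinate.

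We now prove by induction on $a=a_j$ that $W_j$ acts trivially on $M$, and that $\cV_{jj'}$ is standard whenever $a_{j'}\ge a$. For $j=1$ this follows from (\ref{ker}) and Proposition \ref{exterior}. For another column $j$ of length one, the transposition $(1\,j)$ is the swap by the observation, and it transports the result from $1$ to $j$.

Let $a\ge2$, and let $i$ be a column of length $a-1$. By Proposition \ref{rel1}, (\ref{linalg}) and induction, $\cV^i_{ij'}$ is standard for all $j'$ with $a_{j'}\ge a$. In particular the transposition $(i\,j)$ of $E^i$ is the swap. So $W_j$ acts on $M$ as $W_i$ does, that is, trivially. Moreover $\cV^i_{jj'}$ is standard for $j'\ne j$ with $a_{j'}\ge a$. Since $\cV_{jj'}$ is stable under $\mathcal A_i$ and $P_i(r\otimes\cV_{jj'})=\cV^i_{jj'}$, it is standard too.

The last assertion now follows from the observation.
\end{proof}

\subsection{The split case for $n=2$}\label{split}

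Suppose that $n=2$ and $r=\chi_1\oplus\chi_2$, so that $\chi_1\ne\chi_2$. All columns have length one. Hence $\cV^0$ and $\cV$ are constant where the coordinates are isolated, with values $r\otimes E$ and $E$, and each $W_j$ acts through a sum of copies of $\chi_1$ and $\chi_2$. The equality $\ker P_1=\ker(\tau-1)$ holds as before. If $E\ne0$, the character $\chi_1\chi_2$ of $W_1$ occurs in $E^1$. By Proposition \ref{package}(iv), $\chi_1^2$ and $\chi_2^2$ do not. So a transposition acts trivially on every weight space of $r\otimes E$ which it preserves. Therefore
\[E=\bigoplus_k(r^{\otimes d})_k\otimes M_k,\qquad r\otimes E=\bigoplus_k(r^{\otimes(d+1)})_k\otimes M_k',\]
compatibly with permutations, where $k$ counts the factors $\chi_2$. Comparing the two decompositions gives $M'_k\cong M_k\cong M'_{k+1}$. Hence $E\cong M\otimes r^{\otimes d}$, with $W^I$ and the permutations acting trivially on $M$.

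\section{Proof of the main results}\label{sec5}

We extend sections of $\cV$ across codimension two, and then compute the stalk at Breuil's character.

\subsection{Hartogs' theorem}

For an open subset $O\subseteq\DD^I$, let $O^{(m)}$ be the open subset where the coordinates define at least $|I|-m$ distinct divisors.

\begin{lem}\label{hartogs}
Every section of $\cV$ over $O^{(1)}$ extends uniquely to $O$.
\end{lem}

\begin{proof}
Uniqueness follows from Lemma \ref{etale} and the density of $O^{(0)}$, and it persists after enlarging $C$. So local extensions descend and glue. By induction it is enough to extend a section $s$ over $O^{(m-1)}$, with $m\ge2$, to a neighbourhood of a $C$-point $z\in O^{(m)}$.

Choose a coordinate $z_j$ which is not isolated. Near $z_j$, the orbit $Wz_j$ is a compact set of $C$-points, so its nonzero distances to $z_j$ form a discrete set. Choose a small closed disc $B$ around $z_j$ whose boundary circle $\partial B$ avoids the orbits of all the $z_i$. If $B'$ is a small enough polydisc around $(z_i)_{i\ne j}$, then $\partial B\times B'\subseteq O^{(m-1)}$.

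On $\partial B\times B'$ the section $s$ is a Laurent series in $(x_j-z_j)^{1/p^\infty}$, with coefficients in $\pi\widehat\otimes\cO(B')$. If the coordinates of $b\in B'$ do not meet, then $B\times\{b\}\subseteq O^{(1)}$. So the coefficients of the negative powers vanish at $b$. Such points are dense, so these coefficients are zero. Thus $s$ comes from $\pi\widehat\otimes\cO(B\times B')$.

Restriction to $\partial B\times B'$ is injective, so this element is fixed by $N_0$ and $\sF$. It is therefore a section of $\cV$. It agrees with $s$ on the connected set $(B\times B')^{(m-1)}$ by Lemma \ref{etale}.
\end{proof}

\begin{cor}\label{stalk}
Assume that $r$ is indecomposable. Let $z\in\DD^I(C)$ be a point at which coordinates that meet are equal. Then $\cV_z$ is the intersection in $E$ of the standard subspaces for the pairs $j\ne j'$ with $z_j=z_{j'}$.
\end{cor}

\begin{proof}
Generization embeds $\cV_z$ in this intersection, by Lemma \ref{etale} and Proposition \ref{two}. Let $O$ be a small polydisc around $z$. In $O$, two coordinates can meet only if $z_j=z_{j'}$ and $x_j=gx_{j'}$ with $g\in K'^\times$. Such a $g$ acts trivially on $E$. So by Proposition \ref{two} an element of the intersection extends to $O^{(1)}$, and then to $O$ by Lemma \ref{hartogs}.
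\end{proof}

\subsection{The tensor induction}

\begin{proof}[Proof of Theorem \ref{main}]
Divide $I$ into $d$ groups, each containing one column of each length. Let $Z\subseteq\Div^I$ be the locus where the columns of each group are at one point, and where the resulting points $y_1,\dots,y_d$ are distinct.

The multihomogeneous coordinate ring of the flag variety is defined by quadratic relations in every characteristic \cite{KR}. Dually, $\Delta(\theta)$ is the intersection in $\bigotimes_{a=1}^{n-1}\Lambda^ar$ of the subspaces defined by the $\Delta_{a,b}$ for $a<b$. We apply Corollary \ref{stalk} and Proposition \ref{two} (or \S\ref{split}, in which case no coordinates meet on $Z$), and we remove the twist $\nu$. We find that the sheaf given by $\cV_\pi$ on $Z$ is
\[M\otimes\cL^{\boxtimes d},\qquad\cL=(\Delta(\theta)\circ r)\otimes\omega^c,\qquad c=\sum_{a=1}^{n-1}\frac{a(a-1)}2,\]
and that the symmetric group $\mathfrak S_d$ acts by permuting the factors $\cL$.

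For the character $\eta_0$, each $D_a$ is the fibre of the finite \'etale map $\Div\to\Div_{\Qp}$, which has degree $d$. The orderings of this fibre form an $\mathfrak S_d$-torsor over $\Div_{\Qp}$ which maps to $Z$. The descent of $\cL^{\boxtimes d}$ along this torsor is $\tind\cL$. The functor from smooth representations of $\Gamma_{\Qp}$ to sheaves on $\Div_{\Qp}$ remains fully faithful over $C$, since the covers $\DD$ are connected. So Proposition \ref{compare} gives
\[V(\pi)\cong M\otimes\delta\otimes\tind\cL .\]
Finally $c+\sum_{a=1}^{n-1}a^2=(n-1)\cdot n(n-1)/2$, and $\Delta(\theta)$ has degree $n(n-1)/2$. Hence $\delta\otimes\tind\cL=\tind(\Delta(\theta)\circ\rhobar)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{false}]
Suppose that (\ref{conj}) holds. The representation $\tind(\Delta(\theta)\circ\rhobar)$ is contained in $\LL(\rhobar)$. By Theorem \ref{main} the given factor of multiplicity one must occur in it, necessarily once. So $\dim M=m$. Comparing dimensions gives $2^{n(n-1)/2}=\prod_a\binom na$, which is false for $n\ge3$.
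\end{proof}

\subsection{The multiplicity}

\begin{proof}[Proof of Theorem \ref{mult}]
The functor $V$ is left exact and is nonzero on principal series (\cite{Br}, \cite[\S2.1.1]{BHHMS2}). This gives the first assertion.

For the second, choose a basis $v_1,\dots,v_n$ in which $r$ is upper triangular. For $m\in M$ put
\[s_m=m\otimes\bigotimes_{j\in I}(v_1\wedge\dots\wedge v_{a_j})\in E .\]
This is an eigenvector for $W^I$, and it lies in every $\cV_{jj'}$. (In the case of \S\ref{split} this follows from $\cV^0_{01}=\ker(\tau-1)$ by symmetry.) By Lemma \ref{hartogs} it extends to a section over $\DD^I$.

The product map $\DD^d\to H^0(\Omega)\setminus0$ is a v-cover. Its geometric fibres are the orbits of $\ker(W^d\to K^\times)\rtimes\mathfrak S_d$ \cite{Fa}. For each length this group fixes $s_m$. So $s_m$ descends to a section of $\cV_\pi$ over $(H^0(\Omega)\setminus0)^{n-1}$. The torus $T$ acts on this section by a smooth character which does not depend on $m$. Let $T_1\subseteq T$ be a compact open subgroup in its kernel.

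Now $H^0(\Omega)$ is a perfectoid open polydisc of dimension $d\ge2$. By the classical Hartogs theorem, $s_m$ extends to all of $\cY$. By Lemma \ref{etale} it is determined by its value at the trivial character. We get an injection
\[M\hookrightarrow(\pi^{N_0T_1}\otimes C/C^{\circ\circ})^{\sF=1}.\]
The representation $\pi$ is admissible. By \cite[\S3.3]{Em2}, $\pi^{N_0T_1}$ is therefore the direct sum of a finite-dimensional space on which the Hecke operator of $\xi(p)$ is bijective, and of a space on which it is locally nilpotent. The second summand contributes no fixed vectors. The first contributes finitely many, by Lang's theorem. So $\dim M<\infty$.
\end{proof}

\end{document}
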